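\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Differential games with random dynamics]{Stochastic homogenization of noncoercive Isaacs equations:\\ differential games with random dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove almost sure homogenization, in every dimension, for viscous Hamilton--Jacobi--Isaacs equations in which both the dynamics and the running cost are functions of a smooth space-time Gaussian field with finite range of dependence. The viscosity is an arbitrary positive constant. No convexity, coercivity, controllability, incompressibility or smallness is assumed, so no gradient bound is available. In its place we prove a Harnack-type inequality with a subpolynomial constant and apply it at the maximum points of the solution.
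\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the limit as $\eps\to0^+$ of the solutions of
\begin{equation}\label{HJ}\tag{HJ$_\eps$}
\partial_tu^\eps-\eps\nu\Delta u^\eps+H\Big(Du^\eps,\xi\Big(\frac t\eps,\frac x\eps\Big)\Big)=0\qquad\text{in }(0,\infty)\times\R^d.
\end{equation}
Here $\nu>0$, and $\xi$ is a smooth stationary Gaussian field with finite range of dependence. The model Hamiltonian is
\begin{equation}\label{H}\tag{H}
H(p,z)=\max_{b\in B}\min_{a\in A}\{-\ell(a,b,z)-\langle f(a,b,z),p\rangle\},
\end{equation}
with $f$ and $\ell$ bounded and uniformly Lipschitz in $z$. Then $u^\eps$ is the value of a zero-sum stochastic differential game \cite{FlS} in which the environment determines both what the players pay and how they can move. We show that \eqref{HJ} homogenizes with no further condition on $f$ or $\ell$ (Theorem~\ref{thm:hom}), and that macroscopic deviations are exponentially unlikely (Theorem~\ref{thm:exp}).

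Stochastic homogenization of Hamilton--Jacobi equations was first proved for convex coercive Hamiltonians \cite{Sou,RT,LS,KRV}. Time-dependent media were treated in \cite{KV,Sch,JST}, for convex superlinear Hamiltonians. For coercive nonconvex viscous equations in static media, ergodicity suffices in one dimension \cite{KY,Dav}. In higher dimensions it does not, with or without viscosity \cite{Zil,FS,FFZ,Jin}. The positive results of \cite{AC,FS} combine finite range of dependence with coercivity and a homogeneity or star-shapedness condition. For the $G$-equation, which is convex but not coercive, incompressibility of the flow restores controllability at large scales \cite{CS,BIN}.

The closest work is that of Davini, Saona and Ziliotto \cite{DSZ}, which builds on the percolation games of Garnier and Ziliotto \cite{GZ}. They homogenize first-order equations that are neither convex nor coercive, assuming that the dynamics $f$ is oriented and \emph{does not depend on the environment}. Orientation makes one coordinate behave like time. Since $f$ is deterministic, resampling a strip of the environment changes the value by a bounded amount, and Azuma's inequality applies.

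That estimate is lost when $f$ is random. Resampling a strip now changes the point at which the state leaves it, so the value changes by a local oscillation of the solution. At time $t$ the comparison principle bounds this oscillation only by $Ct$, which is the size of the solution itself. The difficulty is already present in
\begin{equation}\label{example}
\partial_tu=\nu\Delta u+c(t,x)|Du|+V(t,x),\qquad\text{with $c$ changing sign}.
\end{equation}
One player steers in $\{c>0\}$ and the other in $\{c<0\}$, and each tries to keep the state in a region that he controls. One has to rule out that both can do so for long times, however small $\nu$ is. We know of no earlier homogenization result for \eqref{example} in a random medium of this kind.

The proof has two parts. The first is a Harnack-type inequality for positive solutions of the homogeneous part of the equation (Proposition~\ref{prop:harnack}). Gaussian concentration says that an environment of probability $T^{-A}$ can change such a solution by at most a factor $T^{C}$. We improve this to $T^{o(1)}$, by looking at the set of times at which the environment matters. If that set has a long description, a random shear of the environment spreads the influence over many locations, and hypercontractivity, applied to a tensor power of the gradient, gives a gain. If it has a short description, we show that a player gains little even when given full control at those times, because his gain can be undone at many independent scales.

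In the second part we condition on the solution having a maximum at the origin, an event of polynomially small probability. We remove the conditioning one range of scales at a time, and conclude that the solution grows as fast at a typical point as at its maximum.

The combination of hypercontractivity with averaging over translations goes back to Talagrand \cite{Tal} and to Benjamini, Kalai and Schramm \cite{BKS}. See \cite{BR} for tail bounds and \cite{Ch1,Ch2} for Gaussian models and growing surfaces. Shear invariance is a standard tool for the Burgers equation \cite{BCK}, and translations of different parts of a potential by different amounts are used to prove superconcentration in \cite{Su}.

Section~\ref{sec:main} contains the assumptions and statements. Section~\ref{sec:red} reduces them to an estimate at a single scale. The concentration estimates are proved in Section~\ref{sec:conc}, and the single-scale estimate in Section~\ref{sec:proof}. The deterministic lemmas and the proof of the reduction are in the appendices.

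\section{Assumptions and main results}\label{sec:main}

Let $d,k\ge1$. Let $W$ be an $\R^k$-valued white noise on $\R\times\R^d$, and let $\varphi$ be a smooth, compactly supported function with values in the $k\times k$ matrices. The environment is
\[
\xi=\varphi*W .
\]
We assume that $H:\R^d\times\R^k\to\R$ satisfies, for some $\beta\ge1$ and all $p,p',z,z'$ and $\alpha\ge0$,
\begin{itemize}
\item[(H1)] $|H(0,z)|\le\beta$ and $|H(p,z)-H(p',z)|\le\beta|p-p'|$;
\item[(H2)] $|H(p,z)-H(p,z')|\le\beta(1+|p|)|z-z'|$;
\item[(H3)] $|H(\alpha p,z)-\alpha H(p,z)|\le\beta|\alpha-1|$.
\end{itemize}
Every Hamiltonian of the form \eqref{H} satisfies these conditions; (H3) comes from the boundedness of $\ell$. Solutions of parabolic equations are strong solutions of at most linear growth (see Appendix~\ref{app:pde}). Solutions of first-order equations are viscosity solutions.

\begin{theorem}\label{thm:hom}
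Let $\nu>0$ and assume {\rm(H1)--(H3)}. There are a deterministic $\beta$-Lipschitz function $\overline H:\R^d\to\R$ and an event of probability one on which the following holds. For every uniformly continuous $g$, the solution $u^\eps$ of \eqref{HJ} with $u^\eps(0,\cdot)=g$ converges locally uniformly in $[0,\infty)\times\R^d$ to the solution of
\[
\partial_t\bar u+\overline H(D\bar u)=0,\qquad \bar u(0,\cdot)=g .
\]
\end{theorem}

This follows from an estimate for linear data. Write the solution of \eqref{HJ} with $\eps=1$ and datum $\langle\theta,x\rangle$ as $\langle\theta,x\rangle+u_\theta(t,x)$.

\begin{theorem}\label{thm:exp}
Under the same assumptions, for all $\theta\in\R^d$ and $\eta>0$ there are $c,C>0$ such that
\[
\P\Big(\sup_{x\in[0,1]^d}|u_\theta(t,x)+t\overline H(\theta)|>\eta t\Big)\le Ce^{-ct}\qquad\text{for all }t>0 .
\]
\end{theorem}

The result can also be stated for oriented games in a static medium, as in \cite{DSZ}. Write $X=(x_0,x)\in\R^{1+d}$ and consider
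\begin{equation}\label{static}
\partial_tU^\eps+\partial_{x_0}U^\eps-\eps\nu\Delta_xU^\eps+H\big(D_xU^\eps,\xi(X/\eps)\big)=0 .
\end{equation}
This equation is parabolic on each hyperplane $\{x_0-t=\mathrm{const}\}$, and is solved there. It corresponds to the oriented random dynamics $(-1,f(a,b,\xi))$ with transversal noise.

\begin{cor}\label{cor:static}
Almost surely, for every uniformly continuous initial datum, $U^\eps$ converges locally uniformly to the solution of $\partial_tU+\partial_{x_0}U+\overline H(D_xU)=0$ with that datum.
\end{cor}

\begin{remark}
The proof uses both $\nu>0$ and the Gaussian structure, and we do not obtain a rate of convergence. The first-order theorem of \cite{DSZ} is therefore not a special case.

When $\nu=0$, random dynamics meets a percolation obstruction. Take $k=1$ and $H(p,z)=-\chi(z)(\Lambda|p|+1)$, where $\chi$ is the projection onto $[-1,1]$. If $(t,0)$ is joined to time $0$ by a $\Lambda$-Lipschitz path in $\{\xi\ge1\}$, then $u_0(t,0)=t$. Such a path in $\{\xi\le-1\}$ gives $u_0(t,0)=-t$. The two events are equally likely, so homogenization fails whenever their probability does not tend to zero. By Theorem~\ref{thm:hom}, any positive viscosity removes this obstruction.
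\end{remark}

\section{Reduction arguments for homogenization}\label{sec:red}

Up to a change of $\beta$, conditions (H1)--(H3) are preserved when $H$ is replaced by $H(\theta+p,z)$, by $-H(-p,z)$, or by $H$ plus a constant. We may therefore take $\theta=0$. After rescaling $t$ and $x$ and translating $W$, we may assume that $\nu=1$ and that $\varphi$ is supported in $[0,1]\times\R^d$. With $G=-H$, the equation is
\begin{equation}\label{eq}
\partial_tu=\Delta u+G(Du,\xi(t,x)).
\end{equation}
We denote its solution operator from time $a$ to time $b$ by $U_{a,b}$. It is monotone, commutes with constants, and satisfies $|U_{a,b}0|\le\beta(b-a)$.

Let $T$ be a large integer and $\T=\R^d/T^2\Z^d$. In the next statement and in Sections~\ref{sec:conc} and~\ref{sec:proof}, the noise and the equation live on $\R\times\T$.

\begin{prop}\label{prop:scale}
For every $\eta>0$ and all large $T$ there is a number $\lambda_T\in[-\beta,\beta]$ such that
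\[
\P\Big(\max_{\T}|U_{0,T}0-\lambda_TT|>\eta T\Big)\le 2/T .
\]
\end{prop}

\begin{prop}\label{prop:red}
Proposition~\ref{prop:scale} implies Theorems~\ref{thm:hom} and~\ref{thm:exp} and Corollary~\ref{cor:static}.
\end{prop}

Proposition~\ref{prop:red} is proved in Appendix~\ref{app:red}. From now on $c$ and $C$ denote positive constants that depend only on $d,k,\beta,\varphi$. Statements are made for $T$ large in terms of these and of the other fixed parameters.

\section{Probabilistic concentration}\label{sec:conc}

\subsection{The logarithmic equation}
By (H3), the limit $G_\infty(p,z)=\lim_{\alpha\to\infty}G(\alpha p,z)/\alpha$ exists. It is positively $1$-homogeneous and $\beta$-Lipschitz in $p$, and
\begin{equation}\label{rec}
|G-G_\infty|\le\beta,\qquad |G_\infty(p,z)-G_\infty(p,z')|\le\beta|p||z-z'| .
\end{equation}
Let $K(t,x,p)$ be measurable, and positively $1$-homogeneous and $\beta$-Lipschitz in $p$. Unless we say otherwise, $K=G_\infty(p,\xi(t,x))$. For $\sigma>0$, let $S^\sigma_{a,b}$ be the solution operator of
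\[
\partial_th=\Delta h+\sigma|Dh|^2+K(t,x,Dh).
\]
Equivalently, $w=e^{\sigma h}$ solves $\partial_tw=\Delta w+K(t,x,Dw)$. Put $\mathcal C=C(\T;[-\log T,0])$. The next two lemmas are proved in Appendix~\ref{app:pde}.

\begin{lemma}\label{lem:pde}
Let $h,h'\in\mathcal C$ and $\delta>0$.
\begin{itemize}
\item[(i)] $S^\sigma h$ belongs to $\mathcal C$ and is nondecreasing in $h$, $K$ and $\sigma$. Moreover $S^{1+\delta}h\le S^1h/(1+\delta)$.
\item[(ii)] Let $\tilde S$ correspond to a homogeneous $\tilde K$, with any Lipschitz constant, such that $|K-\tilde K|\le e(t)|p|$. Then
\[
\tilde S^\sigma h\le S^{\sigma+\delta}h+\frac{\|e\|_{L^2}^2}{4\delta},\qquad
\Big|\sqrt{-\tilde S^1h}-\sqrt{-S^1h}\Big|\le\frac12\|e\|_{L^2}.
\]
\item[(iii)] If $1\le\sigma\le2$ and $r\ge C(b-a+\log T)$, then $S^\sigma_{a,b}h(x)\le S^\sigma_{a,b}h'(x)+\sup_{B(x,r)}(h-h')+T^{-2}$.
\item[(iv)] If $1\le\sigma\le2$, $b-a\ge1$ and $|x-y|\le1/\log T$, then $|S^\sigma_{a,b}h(x)-S^\sigma_{a,b}h(y)|\le C$.
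\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:inh}
Let $G_1(t,x,p)$ and $G_2(t,x,p)$ be Lipschitz in $p$ and satisfy {\rm(H3)}, $|G_i(t,x,0)|\le\beta$ and $|G_1-G_2|\le e(t)(1+|p|)$. Then the corresponding solutions with zero datum differ by at most $Cs\|e\|_{L^2}$ after a time $s\ge1$.
\end{lemma}

\subsection{Shears and a moment estimate}
Time intervals have integer endpoints from now on. We call $[n,n+1)\times\T$ the \emph{slab} $n$. Let $W_n$ be the noise in it and let $\xi_n=\varphi*W_n$, so that $\xi=\xi_{n-1}+\xi_n$ on slab $n$. Put $\F_n=\sigma(W_j:j<n)$ and $\E_n=\E[\,\cdot\mid\F_n]$. We write $\|\cdot\|_r$ for the norm of $L^r(\P)$. Let
\[
\Xi_a=\max_{a\le n<0}\sup|D_x\xi_n| .
\]
For $a\ge-T$ this is a maximum of $T^C$ variables with Gaussian tails. Hence $\|\Xi_a\|_r\le C\log T$ for $r\le4\log T$.

A \emph{shear} is a continuous map $\gamma:\R\to\R^d$ that is affine between consecutive integers. It acts on the noise by $(\gamma W)_n=W_n(\cdot,\cdot+\gamma(n))$. This action preserves $\P$, $\Xi_a$ and each $\F_n$.

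Suppose that $\gamma=0$ on $(-\infty,a+1]$, and let $h$ solve one of our equations from time $a$. Then $h(t,x+\gamma(t))$ solves the equation with the field $\xi(t,x+\gamma(t))$ and the additional term $\langle\dot\gamma,p\rangle$. That field differs from the field of $\gamma W$ by at most $2\Xi_a\int_{t-2}^t|\dot\gamma|$. The two Hamiltonians therefore differ by at most $e(t)|p|$, or by $e(t)(1+|p|)$ in the case of \eqref{eq}, where
\begin{equation}\label{shear}
\|e\|_{L^2}\le C(1+\Xi_a)\|\dot\gamma\|_{L^2}.
\end{equation}

Let $L$ be an even integer with $T^{1/5}\le L\le T$, and let $Q_{n,x}=[n,n+1)\times(x+[0,1)^d)$. A bounded function $F$ of $(W_n)_{-L\le n<0}$ is \emph{regular} if
\begin{align}
|F(W+v)-F(W)|&\le C\Big(\sum_n\sup_x\|v\|^2_{L^2(Q_{n,x})}\Big)^{1/2},\tag{R1}\\
|F(\gamma W)-F(W)|&\le C(\log T+\Xi_{-L})\|\dot\gamma\|_{L^2}\tag{R2}
\end{align}
for all $v\in L^2$ and all shears that vanish outside $[1-L,0]$. If $F$ also depends on the noise before time $-L$, that noise is frozen, and our bounds are uniform in it. By Lemma~\ref{lem:pde}(ii), Lemma~\ref{lem:inh} and \eqref{shear}, the functions
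\[
\big(-S^1_{-L,0}h(0)\big)^{1/2}\quad(h\in\mathcal C)\qquad\text{and}\qquad L^{-1}(U_{-L,0}0)(0)
\]
are regular.

A function that is Lipschitz under shifts $v\in L^2$ has a Malliavin gradient $\nabla F$ with values in $L^2$ \cite[Chapter 5]{Bog}. We use three classical Gaussian inequalities.
\begin{itemize}
\item[(G1)] (Maurey--Pisier \cite{Pis}.) If $\tilde W$ is an independent copy of $W$, $r\ge2$ and $0\le\alpha\le\pi/2$, then
\[
\|F(W\cos\alpha+\tilde W\sin\alpha)-F(W)\|_r\le C\alpha\sqrt r\,\big\|\,\|\nabla F\|_{L^2}\big\|_r .
\]
For $\alpha=\pi/2$ this bounds $\|F-\E F\|_r$. It may be applied to a part of the noise, with the rest frozen.
\item[(G2)] (Nelson \cite{Nel}.) If $W',W''$ are copies of $W$ with correlation $\varrho\in[0,1]$, then $\E[\Phi(W')\Phi(W'')]\le\|\Phi\|_{1+\varrho}^2$.
\item[(G3)] (Maurey \cite{Mau}.) If $X,X'$ are bounded and $X(W+v)\le X'(W)+\|v\|_{L^2}^2/(4\lambda)$ for all $v$, then $\E e^{\lambda X}\,\E e^{-\lambda X'}\le1$.
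\end{itemize}

For $\varsigma\in(0,1]$, let $\gamma$ be the random shear that vanishes outside $[1-L,0]$ and equals, at the integers of this interval, $\varsigma$ times a Brownian bridge independent of $W$.

\begin{prop}\label{prop:moment}
Let $F$ be regular, $-L<a<b\le0$ and $\vartheta\in(0,1)$, and let $q\le\lceil\log T\rceil$ be a positive integer. Let $\mathcal E$ be a finite family of unions of slabs such that $\|\nabla F\|_{L^2(E)}\le\zeta$ almost surely for each $E\in\mathcal E$. Suppose that each $q$-tuple $\mathbf n$ of integers in $[a,b)$ has one of the following properties.
\begin{itemize}
\item[(a)] All its slabs lie in a single $E\in\mathcal E$.
\item[(b)] Some subfamily of $(\gamma(n_i))_i$, taken modulo $T^2\Z^d$, has a joint density bounded by $\rho$.
\end{itemize}
Then
\[
\|\E_bF-\E_aF\|_{2q}\le C\sqrt q\,\big(\varsigma\log T+\sqrt\vartheta+\rho^{\vartheta/(2q)}+|\mathcal E|^{1/(2q)}\zeta\big).
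\]
\end{prop}

\begin{proof}
Put $\psi_n(x;W)=\|\nabla F(W)\|_{L^2(Q_{n,x})}$ and $\Sigma_n=2^d\sum_z\psi_n(z)$, where $z$ ranges over the integer points of $\T$. Apply (R1) to the derivative of $F$ in the direction $\sum_{n,z}\Sigma_n\mathbf 1_{Q_{n,z}}\nabla F/\psi_n(z)$. This gives the first of the relations
\begin{equation}\label{psi}
\sum_n\Sigma_n^2\le C,\qquad \sup\psi_n\le\Sigma_n,\qquad\int\psi_n\le\Sigma_n,\qquad\int\psi_n^2=\|\nabla F\|^2_{L^2(\text{slab }n)} .
\end{equation}
The others follow from the definitions.

\emph{Step 1: averaging.} Let $\Pi=\E_b-\E_a$, and let $\bar F(W)$ be the average of $F(\gamma W)$ over $\gamma$. By (R2) and the shear invariance of $\Xi_{-L}$, for fixed $W$ the variable $F(\gamma W)$ is a Lipschitz function of a standard Gaussian vector, with constant $C\varsigma(\log T+\Xi_{-L})$. Hence $\|F(\gamma W)-\bar F(W)\|_{2q}\le C\sqrt q\,\varsigma\log T$. Each shear preserves $\P$ and commutes with $\Pi$, so
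\[
\|\Pi F\|_{2q}\le\|\Pi\bar F\|_{2q}+C\sqrt q\,\varsigma\log T .
\]

Put $\varrho=(1-\vartheta)/(1+\vartheta)$. Let $W',W''$ be copies of $W$ that are conditionally independent given $W$, each with correlation $\sqrt\varrho$ with $W$. Put $\hat F(W)=\E[\bar F(W')\mid W]$. Applying (G1) to the whole noise, and then to the noise in $[a,b]$, we get
\[
\|\bar F-\hat F\|_{2q}\le C\sqrt{q\vartheta},\qquad
\|\Pi\hat F\|_{2q}\le C\sqrt q\,\big\|\,\|\nabla\hat F\|_{L^2([a,b]\times\T)}\big\|_{2q}.
\]
Let $\tilde\gamma$ be an independent copy of $\gamma$, and define
\[
O=\sum_{a\le n<b}O_n,\qquad O_n=\int\psi_n(x-\gamma(n);\gamma W')\,\psi_n(x-\tilde\gamma(n);\tilde\gamma W'')\,dx .
\]
Then $\|\nabla\hat F\|^2_{L^2([a,b]\times\T)}\le\E[O\mid W]$. By Jensen's inequality it remains to prove
\begin{equation}\label{overlap}
\E O^q=\sum_{\mathbf n}\E\prod_{i=1}^qO_{n_i}\le|\mathcal E|\zeta^{2q}+C^q\rho^\vartheta .
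\end{equation}

\emph{Step 2: proof of \eqref{overlap}.} By the Cauchy--Schwarz inequality, the sum of $O_n$ over the slabs of a set $E\in\mathcal E$ is at most $\zeta^2$. So the tuples of type (a) contribute at most $|\mathcal E|\zeta^{2q}$.

For a tuple of type (b) and $\mathbf x\in\T^q$, let $\Phi_{\mathbf n,\mathbf x}(W)$ be the average over $\gamma$ of $\prod_i\psi_{n_i}(x_i-\gamma(n_i);\gamma W)$. By (G2) and interpolation between $L^1$ and $L^2$,
\[
\E\prod_iO_{n_i}=\int\E[\Phi_{\mathbf n,\mathbf x}(W')\Phi_{\mathbf n,\mathbf x}(W'')]\,d\mathbf x
\le\int\|\Phi_{\mathbf n,\mathbf x}\|_1^{2\vartheta}\|\Phi_{\mathbf n,\mathbf x}\|_2^{2-2\vartheta}\,d\mathbf x .
\]
Jensen's inequality and \eqref{psi} give $\sum_{\mathbf n}\int\|\Phi_{\mathbf n,\mathbf x}\|_2^2\,d\mathbf x\le C^q$. Since $\gamma W$ is independent of $\gamma$,
\[
\int\|\Phi_{\mathbf n,\mathbf x}\|_1^2\,d\mathbf x=\E\prod_i\chi_i\big(\gamma(n_i)-\tilde\gamma(n_i)\big),\qquad
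\chi_i(y)=\int\psi_{n_i}(x;W)\psi_{n_i}(x+y;\tilde W)\,dx,
\]
where $W,\tilde W,\gamma,\tilde\gamma$ are independent. Both $\sup\chi_i$ and $\int\chi_i$ are at most $\Sigma_{n_i}(W)\Sigma_{n_i}(\tilde W)$. Integrate over $\gamma$, using the bound on the integral for the subfamily in (b) and the bound on the supremum for the other indices. The result is at most $\rho\,\E\prod_i\Sigma_{n_i}(W)\Sigma_{n_i}(\tilde W)$, and the sum of this over $\mathbf n$ is at most $C^q\rho$. H\"older's inequality in $(\mathbf n,\mathbf x)$ now gives \eqref{overlap}.
\end{proof}

The first application concerns changes of measure with small entropy.

\begin{cor}\label{cor:light}
Let $F$ be regular, $-L+T^{1/10}\le a<b\le-T^{1/10}$, and $X=\E_bF-\E_aF$. Let $\Q$ be a probability measure whose relative entropy with respect to $\P$, on a $\sigma$-algebra for which $X$ is measurable, is at most $\mathsf e$. Then
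\[
\E_\Q|X|\le C(1+\mathsf e)^{3/4}(\log T)^{-1/4}.
\]
\end{cor}

\begin{proof}
Take $\varsigma=T^{-1/40}$ and $\mathcal E=\emptyset$. The single variable $\gamma(n_1)$ has density at most $\rho=CT^{-1/40}$. For $q<\log T$, the choice $\vartheta=(q/\log T)^{1/2}$ gives $\|X\|_{2q}\le Cq^{3/4}(\log T)^{-1/4}$. For $q\ge\log T$ the same bound follows from (G1). Hence $\E\exp\big(c|X|^{4/3}(\log T)^{1/3}\big)\le2$. Now use the entropy inequality $\E_\Q Z\le\mathsf e+\log\E e^Z$ and Jensen's inequality.
\end{proof}

\subsection{Giving one player full control}
Replacing $K$ by $\beta|p|$ or by $-\beta|p|$ on a time interval gives one of the players full control there. We first show that, on a few short intervals, a small increase of $\sigma$ makes up for the difference.

\begin{lemma}\label{lem:local}
Fix $J\ge1$, $\alpha>0$ and $\delta\in(0,1]$. Let $T^\alpha\le m\le T$, and let $I=[a,b]\subset[-T,0]$ have length between $1$ and $m^2$. Mark at most $J$ disjoint subintervals of $[a+m/2,b]$, each of length at most $m^{1/4}$. Let $S_I^{\pm,\sigma}$ be the operator on $I$ with $K$ replaced by $\pm\beta|p|$ on the marked intervals. Then, for $h\in\mathcal C$ and $x\in\T$,
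\[
\E_a\exp\Big(c\delta\sup_{B(x,1)}\big(S_I^{+,1}h-S_I^{-,1+\delta}h\big)\Big)\le m^{CJ^2}.
\]
\end{lemma}

\begin{proof}
Let $S$ correspond to any choice of signs on the marked intervals. Let $X^\sigma=S^\sigma_{s,t}h_1$, where $h_1\in\mathcal C$ is $\F_s$-measurable. By Lemma~\ref{lem:pde}(ii), $X^\sigma(W+v)\le X^{\sigma+\delta'}(W)+C\|v\|_{L^2}^2/\delta'$ for $v$ supported after time $s$. Thus (G3) and Jensen's inequality give, at every point,
\begin{equation}\label{tau}
\E_s\,e^{c\delta'(X^\sigma-\E_sX^{\sigma+\delta'})}\le1,\qquad
\E_s\,e^{c\delta'(\E_sX^\sigma-X^{\sigma+\delta'})}\le1 .
\end{equation}

Let $\delta'=\delta/(9J)$. Suppose that $S$ and $\tilde S$ differ only on one marked interval $[t,t']$, where $S$ has the sign $+$ and $\tilde S$ has the sign $-$. We claim that, for $1\le\sigma\le2-3\delta'$,
\begin{equation}\label{switch}
\E_a\big[S_I^\sigma h(x)-\tilde S_I^{\sigma+3\delta'}h(x)\big]\le C(\log m)/\delta' .
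\end{equation}
Take $s=t-\lfloor m/2\rfloor$ and $h_1=S^\sigma_{a,s}h$, and write $X_l=S_{s,t}^{\sigma+l\delta'}h_1$ for $0\le l\le3$. With $r=Cm^{1/4}$, Lemma~\ref{lem:pde}(i) and (iii) give
\[
S^\sigma_{a,t'}h(y)-\tilde S^{\sigma+3\delta'}_{a,t'}h(y)\le1+\sup_{y_1,y_2\in B(y,r)}\big(X_0(y_1)-X_3(y_2)\big).
\]
Split the last difference as
\[
(X_0-\E_sX_1)(y_1)+\big(\E_sX_1(y_1)-\E_sX_2(y_2)\big)+(\E_sX_2-X_3)(y_2).
\]
For the middle term, use the shear that vanishes up to time $s+1$ and then moves linearly to $y_1-y_2$ at time $t$. By \eqref{shear} and Lemma~\ref{lem:pde}(ii), this term is at most $C(\log T)^2r^2/(m\delta')\le1$. For the other two terms, use \eqref{tau} on a net of mesh $1/\log T$, together with Lemma~\ref{lem:pde}(iv). Their suprema over $B(x,m^3)$ have expectation at most $C(\log m)/\delta'$. Applying Lemma~\ref{lem:pde}(i) and (iii) on $[t',b]$, we obtain \eqref{switch}.

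Switching the signs one at a time gives
\[
\E_aS_I^{+,1+\delta/3}h(x)\le\E_aS_I^{-,1+2\delta/3}h(x)+CJ^2(\log m)/\delta .
\]
Now apply \eqref{tau} on the whole of $I$, with increment $\delta/3$: the first inequality to $S_I^{+,1}$ and the second to $S_I^{-,1+2\delta/3}$. The Cauchy--Schwarz inequality gives the asserted bound at the single point $x$. A net of mesh $1/\log T$ gives it for the supremum.
\end{proof}

The constant $c\delta$ in this lemma is too small for the union bound that we need. We improve it by applying the lemma at many scales at once.

For a nonempty set $P=\{t_1<\dots<t_r\}$ of integers in $[-L/2,0)$, put $t_0=-L$ and
\[
\kappa(P)=\sum_{i=1}^r\log(1+t_i-t_{i-1}),\qquad\mathcal P(M)=\{P:\kappa(P)\le M\log T\}.
\]
The function $\kappa$ is increasing under inclusion and subadditive under unions. Each $P\in\mathcal P(M)$ has at most $2M\log T$ points. Since $\sum_{n\ge2}n^{-2}<2/3$, we have $\sum_Pe^{-2\kappa(P)}\le2$, and therefore
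\begin{equation}\label{count}
|\mathcal P(M)|\le2T^{2M}.
\end{equation}

Fix integers $N,J,j_*$. For $2\le j\le j_*$ put $m_j=\lfloor T^{5^{-j}}\rfloor$, and let $m_*=m_{j_*}$. The \emph{$j$-blocks} of $P$ are the connected components of
\[
P^j=(P+[-m_j,m_*])\cap(-\infty,0].
\]
If $P\in\mathcal P(M)$, a $j$-block $[a,b]$ has length at most $m_j(\log T)^2$. The $(j+1)$-blocks in it have length at most $m_j^{1/4}$ and lie in $[a+m_j/2,b]$, and the last of them ends at $b$.

We call $(P,j)$ \emph{admissible} if the following hold:
\begin{itemize}
\item $P\in\mathcal P(M)$ and $2\le j\le j_*-N$;
\item each $j$-block contains at most $J$ of the $(j+N)$-blocks;
\item the total number $n$ of $(j+N)$-blocks satisfies $n\log m_j\le10JM(\log T)/j_*$.
\end{itemize}
For a set $E$ of times, let $S^E$ be the operator with $\sigma=1$ and with $K$ replaced by $\beta|p|$ on $E$.

\begin{lemma}\label{lem:free}
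Given $M,A\ge1$ and $\delta\in(0,1]$, there is $N$ such that the following holds for every $J$, all sufficiently large $j_*$, and then all large $T$. For $h\in\mathcal C$, with probability at least $1-T^{-A}$,
\[
S^{P^{j+N}}_{-L,0}h(0)\le S^1_{-L,0}h(0)+3\delta\log T\qquad\text{for all admissible }(P,j).
\]
\end{lemma}

\begin{proof}
Fix an admissible pair. Put $E=P^{j+N}$ and $\hat h(t)=S^{1+\delta}_{-L,t}h$. In this proof, ``block'' means an $i$-block with $j\le i<j+N$. In an $i$-block $I=[a,b]$, mark the $(i+1)$-blocks and put
\[
D_I=\big(S_I^{+,1}\hat h(a)-S_I^{-,1+\delta}\hat h(a)\big)_+ .
\]

\emph{Step 1: a deterministic bound.} By monotonicity, $S^E_I\hat h(a)\le\hat h(b)+D_I$. Also $S^E_{s,t}\hat h(s)\le\hat h(t)$ if $(s,t)$ does not meet $E$. Let $I_l=[a_l,b_l]$, $1\le l\le\bar l$, be the $j$-blocks in increasing order. Fix $i$, and pass through the $i$-blocks of $I_l$ one after another, using Lemma~\ref{lem:pde}(iii). This gives
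\[
\big(S^E_{I_l}\hat h(a_l)-\hat h(b_l)\big)(x)\le T^{-1}+\sum_{i\text{-blocks }I\subset I_l}\ \sup_{B(x,m_j^2)}D_I .
\]
The left side does not depend on $i$, so we may average over the $N$ values of $i$. Passing through $I_1,\dots,I_{\bar l}$ in the same way, we get
\begin{equation}\label{loss}
\big(S^E_{-L,0}h-\hat h(0)\big)(0)\le1+\frac1N\max_{(x_l)}Z_{(x_l)},\qquad
Z_{(x_l)}=\sum_l\ \sum_{\text{blocks }I\subset I_l}\ \sup_{B(x_l,2m_j^2)}D_I .
\end{equation}
The maximum is over sequences of integer points of $\T$ with $|x_l-x_{l-1}|\le C(b_l-b_{l-1})$. The difference $b_l-b_{l-1}$ is at least $m_j$, and at most the distance between the last points of $P$ in $I_{l-1}$ and in $I_l$. So there are at most $T^{2d}e^{2d\kappa(P)}\le T^{4dM}$ such sequences.

\emph{Step 2: independence of the scales.} For a block $I=[a,b]$, let $\mathcal O_I$ be the set of $n\in[a,b)$ such that slab $n$ or slab $n+1$ lies in the unmarked part of $I$. Then $D_I$ is a function of the noise before time $a$ and of $(W_n)_{n\in\mathcal O_I}$.

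The sets $\mathcal O_I$ are pairwise disjoint. Indeed, let a block $I'$ lie in a marked interval $[a',b']$ of $I$. The last slab of $I'$ is marked in $I'$, so $\mathcal O_{I'}\subset[a',b'-2]$, and this interval does not meet $\mathcal O_I$.

Distinct blocks have distinct left endpoints. We may therefore integrate out the families $(W_n)_{n\in\mathcal O_I}$ in decreasing order of left endpoint. Each integration affects only one of the remaining $D_I$, and Lemma~\ref{lem:local} applies to it. There are at most $Nn$ blocks, so for a fixed sequence $(x_l)$,
\[
\E\exp\big(c\delta Z_{(x_l)}\big)\le m_j^{CJ^2Nn}\le T^{CJ^3NM/j_*}\le T
\]
when $j_*$ is large.

\emph{Step 3: conclusion.} Use Markov's inequality, and take a union bound over sequences and, by \eqref{count}, over admissible pairs. With probability at least $1-T^{-A}$, all the variables $Z_{(x_l)}$ are at most $C(M+A)(\log T)/\delta$. Choose $N\ge C(M+A)/\delta^2$. Then the right side of \eqref{loss} is at most $2\delta\log T$. Finally, $\hat h(0)\le S^1_{-L,0}h+\delta\log T$ by Lemma~\ref{lem:pde}(i).
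\end{proof}

Let $[P]$ be the union of the slabs whose time intervals lie in $(P+[0,m_*-1])\cap(-\infty,0]$. A shift of the noise supported in $[P]$ changes $\xi$ only at times in $P^{j_*}$.

\begin{lemma}\label{lem:prune}
Let $M,N\ge1$, $R\ge2$ and $J\ge e^{10NR}$, and let $j_*$ be large. If $P\in\mathcal P(M)$ and $v\in L^2$ is supported in $[P]$, then there is an admissible pair $(P',j)$ such that $\|v-v\mathbf 1_{[P']}\|_{L^2}^2\le\|v\|_{L^2}^2/R$.
\end{lemma}

\begin{proof}
Let $\mu$ be a probability measure on $[P]$ with $|v|^2\,dt\,dx=\|v\|_{L^2}^2\,\mu$. Let $n_j$ be the number of $j$-blocks of $P$, and let $\mathsf h_j$ be the $\mu$-entropy of the partition into $j$-blocks. We have $n_j\le\#\{i:t_i-t_{i-1}>m_j\}$, and $\log m_j$ decreases geometrically. Hence
\[
\sum_jn_j\log m_j\le2\kappa(P)\le2M\log T .
\]
In particular $\mathsf h_{j_*}\le\log n_{j_*}\le\log(3M5^{j_*})\le2j_*$. Since $\mathsf h_j$ is nondecreasing, $\sum_j(\mathsf h_{j+N}-\mathsf h_j)\le2Nj_*$. So each of the inequalities
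\[
n_j\log m_j\le10M(\log T)/j_*,\qquad \mathsf h_{j+N}-\mathsf h_j\le10N
\]
fails for at most $j_*/5$ indices, and both hold for some $j\in[2,j_*-N]$.

Discard each $(j+N)$-block whose mass is at most $1/J$ times the mass of the $j$-block that contains it. By Markov's inequality, the discarded mass is at most $10N/\log J\le1/R$. Let $P'$ be the set of points of $P$ in the remaining blocks. Then $(P',j)$ is admissible.
\end{proof}

\subsection{A Harnack-type inequality}
Inequality (G1) gives the following estimate with a large constant in place of $\eta$. What we need is that the constant can be made arbitrarily small.

\begin{prop}\label{prop:harnack}
Let $\eta>0$, let $T$ be large and $q=\lceil\log T\rceil$. For $h\in\mathcal C$, the function $F=(-S^1_{-L,0}h(0))^{1/2}$ satisfies
\[
\|F-\E_{-L/2}F\|_{2q}\le\eta\sqrt{\log T}.
\]
\end{prop}

\begin{proof}
It suffices to prove the bound with $C\eta$ in place of $\eta$, for $\eta<1/2$. We choose the parameters in the following order. Put $\vartheta=\delta=\eta^2$ and $A=3\log(1/\eta)$. Choose $M_0\ge3$ with $\exp(-\vartheta(M_0/3-1)/8)\le\eta$. Put
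\[
\zeta=\eta e^{-M_0},\qquad R=\lceil(\eta\zeta)^{-2}\rceil,\qquad M=RM_0 .
\]
Take $N$ from Lemma~\ref{lem:free}, then $J$ from Lemma~\ref{lem:prune}, and then $j_*$ large enough for both lemmas.

Let $\mathcal E=\{[P]:P\in\mathcal P(M_0)\}$, and define
\[
\Psi(W)=\inf\Big\{F\Big(W+\sum_iv_i\Big)+\zeta\sum_i\|v_i\|_{L^2}\Big\}.
\]
The infimum is over finite families in which each $v_i$ is supported in a member of $\mathcal E$. Since $0\le\Psi\le F\le\sqrt{\log T}$, we may restrict it to families with $\sum\|v_i\|_{L^2}\le B:=\sqrt{\log T}/\zeta$.

The function $\Psi$ inherits (R1) from $F$. It also inherits (R2), because shears preserve the cost of a family, and a shift of norm at most $B$ changes $\Xi_{-L}$ by at most $CB\le\log T$. By construction, $\|\nabla\Psi\|_{L^2(E)}\le\zeta$ for each $E\in\mathcal E$.

\emph{Step 1: $\Psi$ is close to $F$.} Let $v=\sum v_i$, with $0<B':=\sum\|v_i\|_{L^2}\le B$. We use Maurey's empirical method \cite{Pis81}. Draw $R$ independent vectors, each equal to $B'v_i/\|v_i\|_{L^2}$ with probability $\|v_i\|_{L^2}/B'$. Their average has mean $v$ and variance at most $B^2/R$. So there is $v'$ with $\|v'\|_{L^2}\le B$ and $\|v-v'\|_{L^2}\le B/\sqrt R$, supported in $[P]$ for some $P\in\mathcal P(M)$.

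Lemma~\ref{lem:prune} now gives an admissible pair $(P',j)$ and a function $v''$ supported in $[P']$ such that
\[
\|v-v''\|_{L^2}\le2B/\sqrt R\le2\eta\sqrt{\log T}.
\]
The shift $v''$ changes $K$ only at times in $E'=(P')^{j+N}$, and $K\le\beta|p|$ always. Hence, on the event of Lemma~\ref{lem:free},
\[
F(W+v'')^2\ge-S^{E'}_{-L,0}h(0)\ge F(W)^2-3\eta^2\log T .
\]
By (R1), it follows that $F-\Psi\le C\eta\sqrt{\log T}$ on this event. Since $T^{-A/(2q)}\le\eta$, we obtain $\|F-\Psi\|_{2q}\le C\eta\sqrt{\log T}$.

\emph{Step 2: $\Psi$ is concentrated.} We apply Proposition~\ref{prop:moment} to $\Psi$, with $[a,b]=[-L/2,0]$ and $\varsigma=m_*^{-1/4}$. Given a tuple $\mathbf n$, let $t_1$ be its least entry, and let $t_{i+1}$ be its least entry that is at least $t_i+m_*-1$. This defines a set $P$ such that $[P]$ contains all the slabs of $\mathbf n$. If $P\in\mathcal P(M_0)$, then (a) holds.

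Otherwise, consider the family $(\gamma(t_i))_i$. For this computation put $t_0=1-L$. The successive conditional variances of each coordinate are $\varsigma^2(t_i-t_{i-1})\,t_i/t_{i-1}$. All the gaps are at least $m_*-1$, so the product of these variances is at least $T^{-1}e^{\kappa(P)/3}\ge T^{M_0/3-1}$. A Gaussian vector with covariance $s^2\,\mathrm{Id}$, $s^2\le T$, has density at most $Cs^{-d}$ on $\T$. Thus (b) holds with $\rho=C^qT^{-(M_0/3-1)/2}$.

By the choice of $M_0$ we have $\rho^{\vartheta/(2q)}\le C\eta$. By \eqref{count}, $|\mathcal E|^{1/(2q)}\zeta\le2\eta$. Also $\sqrt\vartheta=\eta$, and $\varsigma\log T\to0$ as $T\to\infty$. Hence $\|\Psi-\E_{-L/2}\Psi\|_{2q}\le C\eta\sqrt{\log T}$. Together with Step 1, this proves the proposition.
\end{proof}

\section{Proof of the homogenization results}\label{sec:proof}

It remains to prove Proposition~\ref{prop:scale}. Let $u(t)=U_{0,t}0$, and let $\mathcal D$ be the set of powers of $2$ in $[T^{1/4},T^{1/2}]$.

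\begin{prop}\label{prop:top}
Let $\eta>0$, let $T$ be large and $|\lambda|\le2\beta$. Suppose that
\[
\P\big(\max_\T u(T)\ge(\lambda+\eta)T\big)\ge1/T .
\]
Then $\E u(s,0)\ge(\lambda-\eta)s$ for at least two thirds of the $s\in\mathcal D$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
Let $\eta\le1/2$, and let $\lambda_T$ be a median of the numbers $\E u(s,0)/s$, $s\in\mathcal D$. The conclusion of Proposition~\ref{prop:top} is false for $\lambda=\lambda_T+2\eta$. Hence $\P(\max u(T)\ge(\lambda_T+3\eta)T)<1/T$. The same argument applied to $-u$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:top}]
The function $\lambda t-u$ solves \eqref{eq} with the Hamiltonian $\lambda-G(-p,z)$. In this proof $U$ and $S$ refer to that Hamiltonian, and $\beta$ is tripled accordingly. For $s\in\mathcal D$ define
\[
g^s_{-s}=0,\qquad g^s_{n+1}=(U_{n,n+1}g^s_n)_+\quad(-s\le n<0).
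\]
Then $0\le g_n^s\le\beta(n+s)$ and $g^s_n\ge U_{-s,n}0$. Let
\[
\mathcal A=\{g^s_0(0)\le1\text{ for all }s\in\mathcal D\}.
\]

\emph{Step 1: $\P(\mathcal A)\ge T^{-C}$.} Suppose that $\max u(T)\ge(\lambda+\eta)T$. Let the maximum $M_*$ of $u(n,x)-\lambda n$ over $\{0,\dots,T\}\times\T$ be attained at time $n_*$. Then $M_*\ge\eta T$, so $n_*\ge\eta T/\beta\ge\sqrt T$.

The solution $\bar g=M_*+\lambda t-u$ is nonnegative at the integer times of $[0,T]$ and vanishes somewhere at time $n_*$. The interior gradient estimate gives $|D\bar g(n_*)|\le CT$. Hence $\bar g(n_*,x)\le1$ for $x$ in a set of measure at least $cT^{-d}$. By comparison, $\bar g$ dominates the above recursion started at any time $n_*-s$. So for these $x$ the environment seen from $(n_*,x)$ belongs to $\mathcal A$. By stationarity and Fubini's theorem, $T^{1+2d}\,\P(\mathcal A)\ge cT^{-d-1}$.

\emph{Step 2: choice of $s$.} Let $\Q=\P(\,\cdot\mid\mathcal A)$, and let $\mathsf H(r)$ be its relative entropy with respect to $\P$ on $\F_{-r}$. The function $\mathsf H$ is nonincreasing, with values in $[0,C\log T]$. Since the slabs are independent under $\P$, the relative entropy of $\Q$ on the slabs in $[-r',-r]$ is at most $\mathsf H(r)-\mathsf H(r')$.

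Apply the discrete Hardy--Littlewood maximal inequality to the sequence $\mathsf H(2^j)-\mathsf H(2^{j+1})$. Since $|\mathcal D|\ge c\log T$, at least two thirds of the $s\in\mathcal D$ satisfy
\begin{equation}\label{ent}
\mathsf H(2^{-j}s)-\mathsf H(2s)\le C(j+1)\qquad\text{for }0\le j\le\log_2s .
\end{equation}
Fix such an $s$ and write $g=g^s$.

\emph{Step 3: the logarithmic variables.} Let $\tau\in(0,1/3)$ be small, and put
\[
L_i=2^{-4^i}s,\qquad y_i=\sqrt{\log(s/L_i)}=2^i\sqrt{\log2}.
\]
Let $i_0$ be the least index with $y_{i_0}\ge1/\tau$, and let $i_1$ be the largest index with $y_{i_1}\le\tau^2\sqrt{\log T}$. For $i_0\le i\le i_1$ we have $L_i\ge T^{1/5}$. Define
\[
Y=\frac{g_0(0)}{2\beta s},\qquad y=\sqrt{-\log Y}\in(0,\infty],\qquad
h_i=\log\frac{g_{-L_i}+\beta L_i}{2\beta s}\in\mathcal C,
\]
and let $F_i=(-S^1_{-L_i,0}h_i(0))^{1/2}$. The datum $h_i$ is $\F_{-L_i}$-measurable, so the results of Section~\ref{sec:conc} apply to $F_i$ with $L=L_i$.

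Let $w\ge0$ solve $\partial_tw=\Delta w+K(t,x,Dw)$ with $w(-L_i)=g_{-L_i}$. By \eqref{rec}, $w+\beta(t+L_i)$ is a nonnegative supersolution of the equation for $U$, and $w-\beta(t+L_i)$ is a subsolution. Hence $|g_0-w(0)|\le\beta L_i$. Since $e^{-F_i^2}=(w(0,0)+\beta L_i)/(2\beta s)$, this gives
\[
\max\Big(Y,\frac{L_i}{2s}\Big)\le e^{-F_i^2}\le Y+\frac{L_i}s ,
\]
and therefore
\begin{equation}\label{Fy}
|F_i-\min(y,y_i)|\le1 .
\end{equation}

\emph{Step 4: removing the conditioning.} Put
\[
\phi_i=\E_\Q\Big[\E_{-L_i/2}\min(y/y_i,1)\Big].
\]
The inner expectation is taken under $\P$. It replaces the noise after time $-L_i/2$ by unconditioned noise.

On $\mathcal A$ we have $y\ge\sqrt{\log s}\ge y_{i_1}$. Let $q=\lceil\log T\rceil$. By H\"older's inequality, Step 1 and Proposition~\ref{prop:harnack},
\[
\E_\Q\big|F_{i_1}-\E_{-L_{i_1}/2}F_{i_1}\big|\le\P(\mathcal A)^{-1/(2q)}\big\|F_{i_1}-\E_{-L_{i_1}/2}F_{i_1}\big\|_{2q}=o\big(\sqrt{\log T}\big).
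\]
Since $y_{i_1}\ge\tau^2\sqrt{\log T}/2$, it follows from \eqref{Fy} that $\phi_{i_1}\ge1-\tau$ for large $T$.

Now let $i_0\le i<i_1$ and $X_i=\E_{-L_{i+1}/2}F_i-\E_{-L_i/2}F_i$. This variable depends only on the slabs in $[-2s,-L_{i+1}/2]$. By \eqref{ent}, the relative entropy of $\Q$ on these slabs is at most $Cy_i^2$. Corollary~\ref{cor:light} gives $\E_\Q|X_i|\le Cy_i^{3/2}(\log T)^{-1/4}$. Using \eqref{Fy} and $\min(y/y_i,1)\ge\min(y/y_{i+1},1)$, we get
\[
\phi_i\ge\phi_{i+1}-\frac{2+\E_\Q|X_i|}{y_i}\ge\phi_{i+1}-\frac2{y_i}-C\Big(\frac{y_i}{\sqrt{\log T}}\Big)^{1/2}.
\]
Both error terms are geometric in $i$, and their sums are at most $C\tau$. Thus $\phi_{i_0}\ge1-C\tau$. Distinguishing whether $y\ge y_{i_0}/2$ or not, we see that $Y\le e^{-y_{i_0}^2/4}+2(1-\min(y/y_{i_0},1))$. Consequently
\begin{equation}\label{small}
\E_\Q\big[\E_{-L_{i_0}/2}Y\big]\le C\tau .
\end{equation}

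\emph{Step 5: the last scale.} Let $V=s^{-1}(U_{-s,0}0)(0)$. Then $V\le2\beta Y$, and $\E V=\lambda-\E u(s,0)/s$. The function $V$ is regular with $L=s$. Put $a=-s+\lceil T^{1/10}\rceil$. By Corollary~\ref{cor:light} and \eqref{ent},
\[
\E_\Q\big|\E_{-L_{i_0}/2}V-\E_aV\big|\le Cy_{i_0}^{3/2}(\log T)^{-1/4}=o(1).
\]
Moreover, $V$ is within $CT^{1/10}/s$ of $s^{-1}(U_{a+1,0}0)(0)$, which is independent of $\F_a$. Hence $|\E_aV-\E V|=o(1)$ uniformly. Together with \eqref{small}, this gives $\E V\le C\tau$ for large $T$. Choosing $\tau$ with $C\tau\le\eta$ completes the proof.
\end{proof}

\appendix

\section{PDE results}\label{app:pde}

Consider $\partial_tu=\Delta u+G(t,x,Du)$, where $G$ is measurable and uniformly Lipschitz in $p$, and $G(t,x,0)$ is bounded. For uniformly continuous data there is a unique continuous strong solution of at most linear growth. The comparison principle holds, because the difference of two solutions solves a linear equation with bounded drift. Interior gradient estimates depend only on $d$ and on the bounds for $G$. These facts are classical \cite{LSU} and require no regularity of $G$ in $(t,x)$.

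The function $(t,y)\mapsto2e^{(1+\beta)t}\sum_i\cosh(y_i-x_i)$ is a supersolution of $\partial_tw=\Delta w+\beta|Dw|$. Hence, for a bounded subsolution $w$ of this equation, $c_0\in\R$ and $c_1\ge0$,
\begin{equation}\label{barrier}
w(0,y)\le c_0+c_1e^{|y-x|/\sqrt d}\ \text{ for all }y\quad\Longrightarrow\quad w(t,x)\le c_0+2dc_1e^{(1+\beta)t}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:pde}]
(i) The first assertion follows from the comparison principle, since constants are solutions. For the second, homogeneity and $h\le0$ give $(1+\delta)S^{1+\delta}h=S^1((1+\delta)h)\le S^1h$.

(ii) The first inequality follows by comparison from $e|p|\le\delta|p|^2+e^2/(4\delta)$. Combined with (i), it gives
\[
-S^1h\le(1+\delta)(-\tilde S^1h)+(1+\delta^{-1})\|e\|_{L^2}^2/4 .
\]
Optimize in $\delta$, and then exchange the two Hamiltonians. This argument applies to any continuous $h\le0$.

(iii) Let $c_*=\sup_{B(x,r)}(h-h')$, and apply \eqref{barrier} to $w=e^{\sigma S^\sigma h}-e^{\sigma(S^\sigma h'+c_*)}$. Initially $w\le e^{(|y-x|-r)/\sqrt d}$, so $w(b,x)\le T^{-6}$. The second exponential is at least $T^{-4}$, and the assertion follows.

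(iv) Let $r=|y-x|>0$, and let $h(t,\cdot)$ denote the solution. The function $h(t,\cdot+(y-x)(t-b+r)_+/r)$ solves an equation whose Hamiltonian equals $K$ before time $b-r$, and differs from $K$ by at most $(2\beta+1)|p|$ afterwards. Apply the second inequality of (ii) to $\sigma h$. It gives $|h(b,x)-h(b,y)|\le C\sqrt{r\log T}\le C$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inh}]
Let $u_1,u_2$ be the solutions and $\mu=\|e\|_{L^2}$. Since $|u_i|\le\beta s$, we may assume $0<\mu\le1$. Put $\Phi(r)=r+\mu r^2/(2\beta s)$ and $w=\Phi(u_1)$. Then $|\Phi'(u_1)-1|\le\mu$. By (H3),
\[
\partial_tw-\Delta w-G_2(t,x,Dw)\le\beta\mu+2e(1+|Du_1|)-\frac{\mu}{\beta s}|Du_1|^2\le\beta\mu+2e+\frac{\beta se^2}\mu .
\]
By comparison, $u_1\le w\le u_2+C\mu s$. The reverse inequality follows by symmetry.
\end{proof}

\section{Proof of Proposition~\ref{prop:red}}\label{app:red}

We now work on $\R^d$, with the normalizations of Section~\ref{sec:red}.

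\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Let $u(t)=U_{0,t}0$ and $Q=[0,T]^d$. Couple the noises on $\R^d$ and on $\T$ so that the two fields agree on $B(0,T^2/4)$. The two solutions differ by at most $2\beta T$. The barrier used for \eqref{barrier} then shows that they differ by at most $1$ on $\{T\}\times Q$. By Proposition~\ref{prop:scale},
\begin{equation}\label{single}
\P\Big(\sup_Q|u(T)-\lambda_TT|>\eta T+1\Big)\le2/T .
\end{equation}

The function $V_n=U_{nT+1,(n+1)T}0$ is independent of $\F_{nT}$ and is within $\beta$ of $U_{nT,(n+1)T}0$. Apply \eqref{barrier} to $u-U_{nT,\,\cdot}\,0$, using $r_+\le\sqrt d\,e^{r/\sqrt d}$. This gives
\[
u((n+1)T,x)\le V_n(x)+\beta+1+\sup_y\big\{u(nT,y)-(|y-x|-CT)_+\big\}.
\]
For $\Lambda\ge1$ put $Z_n=\E\exp(\Lambda T^{-1}\sup_Qu(nT))$. Cover $\R^d$ by translates of $Q$, and use stationarity, independence and \eqref{single}. For $T$ large in terms of $\Lambda$ and $\eta$, we get
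\[
Z_{n+1}\le2e^{\Lambda(\lambda_T+2\eta)}\sum_{z\in\Z^d}e^{-(|z|-C)_+}\,Z_n=C_1e^{\Lambda(\lambda_T+2\eta)}Z_n ,
\]
where $C_1$ does not depend on $\Lambda$. Choose $\Lambda\ge\eta^{-1}\log C_1$, and then fix $T$. By Markov's inequality,
\[
\P\Big(\sup_Qu(nT)>(\lambda_T+4\eta)nT\Big)\le e^{-\Lambda\eta n}.
\]
The same argument applies to $-u$.

Moving the initial time by at most $T$ changes the solution by at most $\beta T$. By stationarity in time, the probability that $\sup_Q|u(t)-\lambda_Tt|>5\eta t$ therefore decays exponentially in $t$. Since $\eta$ is arbitrary, $\E u(t,0)/t$ converges, and its limit is within $5\eta$ of $\lambda_T$. We define $-\overline H(\theta)$ to be this limit for the Hamiltonian $H(\theta+\cdot,\cdot)$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom} and Corollary~\ref{cor:static}]
Let $u_\theta(s;t,x)$ be the solution for the Hamiltonian $H(\theta+\cdot,\cdot)$ with zero datum at time $s$. By comparison, $|u_\theta-u_{\theta'}|\le\beta|\theta-\theta'|(t-s)$. So $\overline H$ is $\beta$-Lipschitz. We claim that almost surely, for every $\theta$,
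\begin{equation}\label{unif}
\sup\big\{|u_\theta(s;t,x)+(t-s)\overline H(\theta)|:-R\le s\le t\le R,\ |x|\le R\big\}=o(R)\qquad\text{as }R\to\infty .
\end{equation}
It suffices to treat rational $\theta$ and $t-s\ge\sqrt R$. For integer $s$ and $t$, the claim follows from Theorem~\ref{thm:exp}, stationarity and the Borel--Cantelli lemma. It extends to real $s$ because $u_\theta$ is Lipschitz in $s$, and to real $t$ by \eqref{barrier}.

We finish with the perturbed test function method \cite{Eva}. By the comparison principle and uniform approximation, we may assume that $g$ has bounded first and second derivatives. Then $|u^\eps-g|\le C_gt$ for $\eps\le1$. So the half-relaxed limits $u^*$ and $u_*$ are finite and equal $g$ at $t=0$.

Suppose that a smooth $\phi$ touches $u^*$ strictly from above at a point where $D\phi=\theta$ and $\partial_t\phi+\overline H(\theta)>0$. By \eqref{unif}, the functions
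\[
\phi^\eps(t,x)=\phi(t,x)+\eps u_\theta(0;t/\eps,x/\eps)+t\overline H(\theta)
\]
converge to $\phi$ locally uniformly. By (H1), the left side of \eqref{HJ} evaluated at $\phi^\eps$ is at least
\[
\partial_t\phi+\overline H(\theta)-\eps\Delta\phi-\beta|D\phi-\theta| .
\]
For small $\eps$ this is positive in a fixed cylinder around the contact point. Comparing $u^\eps$ with $\phi^\eps$ in that cylinder contradicts the strictness of the contact. Thus $u^*$ is a subsolution of the effective equation. In the same way, $u_*$ is a supersolution. The comparison principle for the effective equation gives $u^*=u_*=\bar u$, which proves Theorem~\ref{thm:hom}.

For the corollary, let $s_\eps\to s$. The function $U^\eps(t,s_\eps+t,x)$ solves \eqref{HJ} with the field shifted in time by $s_\eps/\eps$, and its initial datum converges uniformly. Estimate \eqref{unif} is uniform in the initial time, so the preceding argument applies with $u_\theta(s_\eps/\eps;(s_\eps+t)/\eps,x/\eps)$. Since the family $s_\eps$ is arbitrary, $U^\eps$ converges locally uniformly to the stated limit.
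\end{proof}

\end{document}
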